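\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\LR}{\mathbf{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\iso}{\cong}
\newcommand{\longra}{\longrightarrow}
\newcommand{\gens}[1]{\langle #1\rangle}
\newcommand{\Nfin}{N_{\mathrm{fin}}}
\newcommand{\hMod}{\mathrm{hMod}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Ker}{\mathrm{Ker}}
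\newcommand{\Img}{\mathrm{Im}}

\title[Reduced structure groups of rank one]{Reduced structure groups of rank one:\\ a counterexample to a conjecture of Weinberger and Yu}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed oriented manifold of dimension $4k-1\geqslant 7$.
S~Weinberger and G~Yu (2015) conjectured that the structure group of $M$, modulo the action of self-homotopy equivalences, has rank at least the number of orders of torsion elements in $\pi_1M$.
We disprove this.
In each such dimension, there are manifolds with arbitrarily many orders of torsion for which the rank is one, the least value that the Chang--Weinberger invariant allows.

The cause is a failure of Witt cancellation for singular hermitian forms, over a group built from Baumslag's metabelian group.
Handle theory turns this failure into self-equivalences.
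By A~Ranicki's composition formula, they act on the structure group as translations of infinite order.
\end{abstract}

\maketitle

%------------------------------------------------------------------------------
\section{Introduction}

Let $k>1$, and let $M$ be a closed connected oriented manifold of dimension $4k-1$.
Its topological structure group $\cS(M)$ consists of classes $[f]$ of homotopy equivalences $f:M'\longra M$ from closed manifolds.
The group $\hMod^+(M)$ of orientation-preserving self-homotopy equivalences acts by $u\cdot[f]:=[u\circ f]$, which changes $f$ but not $M'$.
To measure the manifolds rather than the maps, S~Weinberger and G~Yu \cite[\S3]{WY} introduced the \emph{reduced structure group}
\[
\widetilde{\cS}(M) ~:=~ \cS(M)\,\big/\,\big\langle\, u\cdot\theta-\theta ~\big|~ u\in\hMod^+(M),\ \theta\in\cS(M)\,\big\rangle .
\]
Write $\Nfin(\Gamma)$ for the number of integers $n>1$ that are orders of elements of a group $\Gamma$.

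\begin{conj}[Weinberger--Yu]
The rank of $\widetilde{\cS}(M)$ is at least $\Nfin(\pi_1M)$.
\end{conj}

The $L^2$-$\rho$-invariant of S~Chang and S~Weinberger \cite{CW} supplies one unit of rank whenever $\pi_1M$ has torsion.
Weinberger and Yu proved the conjecture for residually finite groups.
In general the action is affine, by the composition formula of A~Ranicki \cite{Ranicki_comp}:
\begin{equation}\label{eqn:comp}
u\cdot\theta ~=~ [u]+u_*\theta .
\end{equation}
If one divides only by the linear parts $u_*$, then the conjectured bound holds for all groups that are strongly finitely embeddable into Hilbert space, by S~Weinberger, Z~Xie, and G~Yu \cite{WXY}.
The translation parts $[u]$ were left open.
We show that they can absorb everything except the Chang--Weinberger invariant.

\begin{thm}[Rank Theorem]\label{thm:rank}
Let $k>1$ and $a>1$ be integers.
There exists a closed connected oriented smooth manifold $M$ of dimension $4k-1$ such that:
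\begin{enumerate}
\item $\Nfin(\pi_1M)=\rank\,\cS(M)=2a+1$;
\item $\cS(M)$ has a subgroup of rank $2a$, every element of which is represented by a self-equivalence in $\hMod^+(M)$ inducing the identity on $\pi_1M$;
\item $\widetilde{\cS}(M)$ has rank one.
\end{enumerate}
In particular, the Weinberger--Yu conjecture is false in every dimension $4k-1\geqslant7$.
\end{thm}

The statement and proof apply both to the simple structure group, with simple self-equivalences, and to the $h$-cobordism structure group.
The group $\Gamma=\pi_1M$ depends only on $a$.
Write $\sign$ and $\sign^{(2)}$ for the ordinary and $L^2$-signatures on $L^s_{4k}(\Z\Gamma)=L^s_0(\Z\Gamma)$.

\begin{cor}\label{cor:rho}
Let $\eta$ be a real-valued invariant of closed oriented smooth $(4k-1)$-manifolds with fundamental group identified with $\Gamma$, under diffeomorphisms respecting these data.
Suppose Wall realization of any $x\in L^s_0(\Z\Gamma)$ changes $\eta$ by $\lambda(x)$, for some homomorphism $\lambda$.
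Then $\lambda$ is a linear combination of $\sign$ and $\sign^{(2)}$.
\end{cor}

Over a finite group, every component of the multisignature is the variation of such an invariant.
The corollary says that $\Gamma$ has no further delocalized $\rho$-invariants for the signature operator, of the kind proposed by J~Lott \cite{Lott}, however one might regularize them.

\begin{rem}\label{rem:Khan}
We take our approach from Q~Khan's classification of free cyclic actions on $S^1\times S^n$ \cite[\S\S4, 6]{Khan}.
He passes from structures to manifolds by observing that \eqref{eqn:comp} gives
\begin{equation}\label{eqn:power}
[u^n] ~=~ n\,[u] \qquad\text{whenever } u_*[u]=[u].
\end{equation}
He applies this to self-equivalences of odd order and structure groups without odd torsion.
Then $[u]=0$, and a lattice of $\rho$-invariants survives in the set of manifolds, up to finite ambiguity.
We use the identity in the opposite direction: a single $u$, with $[u]$ of infinite order in that lattice, collapses a whole line of it to one manifold.
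\end{rem}

\begin{rem}\label{rem:credit}
Three other ideas are borrowed.
Our groups start from G~Baumslag's finitely presented overgroups of lamplighter groups \cite{Baumslag}.
Operators over a lamplighter group that decompose into finite intervals were analyzed by W~Dicks and T~Schick \cite{DS}, and P~Piazza and T~Schick \cite{PS} used that circle of examples to show that a delocalized eta invariant can diverge.
The form that we place on an interval is a discrete version of C\,T\,C~Wall's non-additivity of the signature \cite{Wall_nonadd}.
\end{rem}

The proof has an algebraic half and a geometric half.
Let $\Gamma$ be any group.
A hermitian form on a finitely generated projective $\Q\Gamma$-module, possibly singular, is called \emph{admissible} if it becomes nonsingular under the augmentation $\Q\Gamma\longra\Q$.
Write $\cW(\Gamma)$ for the Grothendieck group of isometry classes of admissible forms, modulo the hyperbolic forms $\bH(P)$.
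Extension of scalars defines a homomorphism
\[
\iota ~:~ L_0^s(\Z\Gamma)\longra L_0^p(\Q\Gamma)\longra\cW(\Gamma).
\]
Its kernel records the failure of cancellation of singular forms.

\begin{thm}\label{thm:algebra}
Let $a>1$.
There is a finitely presented group $\Gamma$, whose elements of finite order have as orders exactly the divisors of $3\cdot2^a$, with the following properties.
\begin{enumerate}
\item The space $L_0^s(\Z\Gamma)\otimes\R$ has a basis $\{\gens{n}: n\mid 3\cdot 2^a\}$ fixed by all automorphisms of $\Gamma$.
Here $\gens{1}$ spans the image of $L_0(\Z)\otimes\R$.
For all $n$ we have $\sign\gens{n}=1$, and for $n>1$ we have $\sign^{(2)}\gens{n}=0$.
\item The subspace $\Ker(\iota)\otimes\R$ contains $\gens{n}-\gens{n'}$ for all $n,n'>1$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:geometry}
Let $\Gamma$ be finitely presented, let $x_1,\ldots,x_r\in\Ker(\iota)$, and let $k>1$.
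There is a closed connected oriented smooth $(4k-1)$-manifold $M$ with $\pi_1M=\Gamma$ and with $H_i(M;\Q)=0$ for $2<i<4k-3$, such that for each $j$ there are Wall realizations on $M$ of $16x_j$ and of $-16x_j$ that are diffeomorphic.
The diffeomorphism preserves orientation and induces the identity on $\Gamma$.
\end{thm}

Theorem~\ref{thm:algebra} occupies Sections~\ref{sec:group}--\ref{sec:forms}, whose core is Proposition~\ref{prop:cancel}.
Theorem~\ref{thm:geometry} is proven in Section~\ref{sec:handles}.
The two are combined with \eqref{eqn:comp} in Section~\ref{sec:action}.

%------------------------------------------------------------------------------
\section{Construction of the fundamental group}\label{sec:group}

The first stage is group theory.
We shall use standard facts on amalgams and HNN extensions \cite{Serre}, chiefly that an element of finite order is conjugate into a vertex group.

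Fix $q\in\{3,4\}$, and write $p$ for the characteristic of $\F_q$ and $\ell:=q-1$.
The symmetric group on the set $\F_q$ is $\Sigma=\F_q\rtimes S$, where $S$ is the group of $\F_p$-linear automorphisms of $\F_q$.
Let $s\in S$ be multiplication by a generator of $\F_q^\times$.
It has prime order $\ell$.
Define
\[
V ~:=~ \F_q[t^{\pm1},(1-t)^{-1}] \qquad\text{and}\qquad B ~:=~ V\rtimes(\gens{t}\times\gens{\sigma}\times S).
\]
Here the infinite cyclic groups $\gens{t}$ and $\gens{\sigma}$ act by multiplication by $t$ and by $1-t$, and $S$ acts on coefficients.
The element $\omega:=(-1)\,\sigma t^{-1}$, where $-1\in\gens{s}$, acts by multiplication by $1-t^{-1}$.
Put $E_i:=\F_q\,t^i\leqslant V$, and identify $\Sigma$ with $E_0\rtimes S\leqslant B$.

The elements of $V$ that are regular at $t=0$ form the ring $V_0=\F_q[(1-t)^{\pm1}]$.
Those regular at $t=\infty$ form $V_\infty=\F_q[(1-t^{-1})^{\pm1}]$.
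We obtain finitely generated subgroups
\[
B_0 ~:=~ V_0\rtimes(\gens{\sigma}\times S) \qquad\text{and}\qquad B_\infty ~:=~ V_\infty\rtimes(\gens{\omega}\times S),
\]
with intersection $B_{0\infty}=(V_0\cap V_\infty)\rtimes S$.
Evaluation at $0$ and at $\infty$ defines retractions $\eps_0:B_0\longra\Sigma$ and $\eps_\infty:B_\infty\longra\Sigma$.
Observe that
\begin{equation}\label{eqn:kernels}
\sigma,\ E_1 ~\subset~ \Ker\,\eps_0 \qquad\text{and}\qquad \omega,\ E_{-1} ~\subset~ \Ker\,\eps_\infty .
\end{equation}
For $i=2,3$, consider also the finitely generated subgroup $J_i:=\F_q[t^{\pm1}]\rtimes(\gens{t^i}\times S)$.

\begin{lem}\label{lem:Bplus}
There is a finitely presented group $B^+$, obtained from $B$ by finitely many HNN extensions along $J_2$ and $J_3$, that has only finitely many conjugacy classes of elements of finite order.
Their orders divide $12$.
\end{lem}

\begin{proof}
First, $B$ is finitely presented, by Baumslag's argument \cite{Baumslag}.
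Take generators $\Sigma,t,\sigma$, and put $E_i:=t^iE_0t^{-i}$.
Impose that $t$, $\sigma$, $S$ commute with one another, that $[E_0,E_1]=1$, and that $\sigma c\sigma^{-1}=c\,(tct^{-1})^{-1}$ for $c\in E_0$.
If $[E_i,E_j]=1$ for $|i-j|\leqslant n$, then conjugating $[E_0,E_n]=1$ by $\sigma$ gives $[E_0,E_{n+1}]=1$.
So the normal closure of $E_0$ is abelian, and it is $V$.

Next, $\F_q[t^{\pm1}]$ is free over $\F_q[t^{\pm3}]$ with basis $1,t,t^2$.
So $GL_3(\F_p[t^{\pm3}])$ acts on $J_3$ by automorphisms fixing $t^3$ and $S$.
Adjoin a stable letter for each element of $GL_3(\F_p)$ and one for $\mathrm{diag}(t^3,1,1)$.
These matrices generate all elementary matrices with monomial entries.
Adjoin one more letter for the monomorphism $\theta:J_2\longra J_3$ that fixes $S$, sends the group element $t^2$ to $t^3$, and is given on Laurent polynomials by
\[
f_0(t^2)+tf_1(t^2) ~\longmapsto~ f_0(t^3)+tf_1(t^3).
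\]
The result $B^+$ is finitely presented, and all of the stable letters commute with $S$.

An element of finite order in $B^+$ is conjugate to $f\gamma$ with $f\in V$ and $\gamma\in S$, so it has order at most $4$.
Conjugating by powers of $\sigma$ and $t$, assume $f$ is a polynomial.
Suppose $\deg f\geqslant6$, say $3m-3\leqslant\deg f<3m$ with $m\geqslant3$.
Write $f=\sum_{i=0}^2t^if_i(t^3)$ with $\deg f_i<m$.
If no $f_i$ is zero, then their three leading coefficients are linearly dependent over $\F_p$, so elementary operations lower the degree of one $f_i$ and fix the others.
Repeating this and permuting, we reach $f_2=0$.
Then $\theta^{-1}(f)$ has degree less than $2m\leqslant3m-3$.
By induction, our element is conjugate to some $f\gamma$ with $\deg f<6$.
\end{proof}

Now fix $a>1$.
Write $\mathrm{Dih}$ for the dihedral group of order $2^a$.
Define a finite group $D\geqslant\Sigma$:
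\[
D ~:=~ \begin{cases}\mathrm{Dih}\wr\Sigma=\mathrm{Dih}^3\rtimes\Sigma&\text{if } q=3\\ \Sigma&\text{if } q=4.\end{cases}
\]
Its exponent divides $3\cdot2^a$.
If $q=3$, then $D$ has elements of orders $2^a$ and $3$, so every divisor of $3\cdot2^a$ is an order in $D\times D$.

We attach two copies of $D$ to $B^+$, one at $0$ and one at $\infty$.
First, form the amalgam
\[
G' ~:=~ B^+\ast_{B_0}(B^+\times D) \qquad\text{via}\qquad b\longmapsto(b,\eps_0b).
\]
Regard $B$ as a subgroup of the first factor, and write $D_L:=1\times D$.
The subgroups $B_\infty$ and $D_L\rtimes B_{0\infty}$ of the two factors both meet $B_0$ in $B_{0\infty}$.
So, by normal forms, they generate
\begin{equation}\label{eqn:H}
H ~=~ B_\infty\ast_{B_{0\infty}}(D_L\rtimes B_{0\infty}).
\end{equation}
The group $H$ is generated by $B_\infty$ and $D_L$.
Extend $\eps_\infty$ over $H$ by killing $D_L$.
Second, form
\[
G_q ~:=~ G'\ast_H(G'\times D) \qquad\text{via}\qquad h\longmapsto(h,\eps_\infty h).
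\]
Again regard $G'$ as the first factor, and write $D_R:=1\times D$.
By construction, $b\in B_0$ acts on $D_L$ as conjugation by $\eps_0b$, and $h\in H$ acts on $D_R$ as conjugation by $\eps_\infty h$.

\begin{lem}\label{lem:K}
Let $Q:=E_0E_1\rtimes\gens{s}$, and let $K\leqslant G_q$ be generated by $Q$, $D_L$, and $tD_Rt^{-1}$.
There is an isomorphism $K\iso Q\times D\times D$ that takes $D_L$ and $tD_Rt^{-1}$ to the last two factors and takes $g\in Q$ to $(g,\,\eps_0g,\,\eps_\infty(t^{-1}gt))$.
\end{lem}

\begin{proof}
Since $Q\leqslant B_0$, we have $D_LQ\iso Q\times D$ inside the second factor of $G'$.
Recall that $t^{-1}=(-1)\,\omega\sigma^{-1}$, and that $\sigma$ and $-1$ normalize $D_L$.
So $t^{-1}D_Lt=\omega D_L\omega^{-1}$, which lies in the kernel of $\eps_\infty:H\longra\Sigma$.
Also $t^{-1}Qt\leqslant B_\infty$.
Thus $t^{-1}(D_LQ)t\leqslant H$, and together with $D_R$ this subgroup generates $t^{-1}(D_LQ)t\times D$ inside the second factor of $G_q$.
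\end{proof}

The group $G_q$ is finitely presented, since $B_0$ and $H$ are finitely generated.
Each of its elements of finite order is conjugate into one of finitely many copies of subgroups $B^+$, $B^+\times D$, or $B^+\times D\times D$.
By Lemma~\ref{lem:Bplus}, there are finitely many conjugacy classes of them, and their orders divide $3\cdot2^a$.

Finally, \emph{define} $\Gamma$ from the free product $G_3\ast G_4$ by finitely many HNN extensions along finite cyclic subgroups, which make any two elements of the same finite order conjugate.
Then $\Gamma$ is finitely presented, and its finite orders are exactly the divisors of $3\cdot2^a$.

%------------------------------------------------------------------------------
\section{Calculation of the surgery group}\label{sec:L}

For the second stage, abbreviate $\LR_n(G):=L_n^s(\Z G)\otimes\R$.
This functor commutes with directed unions.
We quote three results.
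\begin{itemize}
\item[(W)] For a finite group $G$, the spaces $\LR_{\mathrm{odd}}(G)$ vanish.
The multisignature identifies $\LR_0(G)$ and $\LR_2(G)$ with the real spans of the real and of the purely imaginary virtual characters, respectively \cite[\S13A]{Wall_book}.
\item[(R)] The map $L_0^s(\Z G)\longra L_0^p(\Q G)$ is bijective after inverting $2$ \cite[\S3.6]{Ranicki_exact}.
\item[(C)] If $G$ is the fundamental group of a finite graph of groups, then there is an exact sequence (see \cite{Cappell} and \cite{BL})
\[
\cdots\longra\bigoplus_{\text{edges}}\LR_n(G_e)\longra\bigoplus_{\text{vertices}}\LR_n(G_v)\longra\LR_n(G)\longra\bigoplus_{\text{edges}}\LR_{n-1}(G_e)\longra\cdots .
\]
\end{itemize}

Let $\cR(G)$ be the real vector space with basis the elements of finite order in $G$, taken up to conjugacy and inversion.
For finite $G$, statement (W) gives an isomorphism $\LR_0(G)\iso\cR(G)$ that is natural for inclusions.
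Explicitly, if a form over $\R G$ is positive definite on $\pi_+\R G$ and negative definite on $\pi_-\R G$, for idempotents $\pi_\pm$, then its class is that of $\pi_+-\pi_-$.
For any $G$, induction from finite cyclic subgroups now defines a natural map $\cR(G)\longra\LR_0(G)$.
Say that $G$ is \emph{standard} if this map is an isomorphism.

A finite group is \emph{ambivalent} if each element is conjugate to its inverse.
Say that $G$ is \emph{thin} if it is the fundamental group of a finite graph of locally finite groups, in which each edge group is a directed union of ambivalent finite groups.

\begin{lem}\label{lem:standard}
A thin group is standard and has $\LR_{-1}=0$.
The fundamental group of a finite graph of standard groups with thin edge groups is standard.
\end{lem}

\begin{proof}
By (W), a locally finite group is standard and has $\LR_{-1}=0$.
If it is a directed union of ambivalent finite groups, then also $\LR_{-2}=0$.
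So $\LR_{-1}=0$ for thin groups, by (C).

For any finite graph of groups, there is an exact sequence
\[
\textstyle\bigoplus_e\cR(G_e)\longra\bigoplus_v\cR(G_v)\longra\cR(G)\longra0,
\]
since an element of finite order has a nonempty connected fixed set in the Bass--Serre tree.
Compare it with (C).
If all $G_v$ and $G_e$ are standard and all $\LR_{-1}(G_e)$ vanish, then $G$ is standard.
Apply this first to a thin group and then to the general case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}(1)]
For each finite $S$-submodule $U\leqslant V$, the group $U\rtimes S$ is ambivalent.
Indeed, let $f\in U$ and $\gamma\in S$.
If $\gamma=1$, then $f$ is inverted by $-1\in S$.
If $\gamma$ has order $2$, then $f\gamma$ is inverted by $\gamma$ when $q=4$, and it is an involution when $q=3$.
If $\gamma$ has order $3$, then $f\gamma$ is conjugate to $\gamma$, which is inverted in $S$.

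Also $D$ is ambivalent.
This is clear for $q=4$.
For $q=3$, a conjugacy class in the wreath product is determined by the cycle lengths and the conjugacy classes of the cycle products, and $\mathrm{Dih}$ is ambivalent.

Therefore $J_2$, $J_3$, $B_0$, $B_\infty$, and $V\rtimes(\gens{t}\times S)$ are thin, each being a graph of groups with one vertex and one loop.
So is $H$, by \eqref{eqn:H}.
The product of any of these with a power of $D$ is thin too.
Now Lemma~\ref{lem:standard} shows in turn, for all $i\geqslant0$, that $B\times D^i$, $B^+\times D^i$, $G'\times D^i$, and $G_q$ are standard.
Finite groups are thin, so $\Gamma$ is standard.

Let $\gens{n}\in\cR(\Gamma)=\LR_0(\Gamma)$ be the class of any element of order $n$.
These form a basis, and automorphisms preserve orders.
Over a finite group, $\sign$ is the sum of all coefficients and $\sign^{(2)}$ is the coefficient of the identity.
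Both are unchanged by induction.
\end{proof}

%------------------------------------------------------------------------------
\section{Failure of cancellation for singular forms}\label{sec:forms}

Fix $q\in\{3,4\}$ again, and put $R:=\Q\Gamma\supset\Q G_q$.
Modules are right modules, elements of $R$ act by left multiplication, and a self-adjoint $h\in R$ gives the form $\xi^*h\xi'$.
For $y\in R$, write $y_i:=t^iyt^{-i}$.
Let $e,\varpi\in\Q\Sigma$ be the averaging idempotents of $E_0=\F_q$ and of $\gens{s}$.
So $e$ is central in $\Q\Sigma$, and $e_i$ is the average over $E_i$.

Select primitive central idempotents $z_L,z_R\in\Q D$.
Using $\Sigma\leqslant D$, define self-adjoint idempotents
\[
\bar\kappa^L:=z_L(1-e)\varpi \qquad\text{and}\qquad \bar\kappa^R:=z_R(1-e)\varpi \qquad\text{in } \Q D .
\]
There is an identification $D_L\Sigma=\Sigma\times D$, under which $\Sigma\leqslant B$ is the diagonal.
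Let $\kappa^L\in\Q[D_LE_0]$ correspond to $e\otimes\bar\kappa^L$.
Likewise, let $\kappa^R\in\Q[D_RE_0]$ correspond to $e\otimes\bar\kappa^R$.
These are self-adjoint idempotents of $R$.
They commute with $s$.
They are annihilated by $e$, since the diagonal copy of $e$ multiplies $e\otimes\bar\kappa$ to $e\otimes e\bar\kappa=0$.
Define
\[
\alpha:=2(1-e)-3\kappa^L \qquad\text{and}\qquad \beta:=2(1-e)-3\kappa^R .
\]

\begin{lem}\label{lem:relations}
The elements $\alpha$ and $\beta$ commute with $s$ and are annihilated by $e$.
Moreover:
\begin{enumerate}
\item $\alpha_0$ commutes with $E_1$, and $\beta_1$ commutes with $E_0$;
\item $\sigma\alpha_0\sigma^{-1}$ and $\sigma\beta_1\sigma^{-1}$ commute with $E_1$;
\item $e_1\,\sigma\alpha_0\sigma^{-1}=e_1\alpha_0$ and $e_1\,\sigma\beta_1\sigma^{-1}=e_1\beta_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate from \eqref{eqn:kernels}.
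Conjugation by $\sigma$ fixes $D_L$ and sends $c\in E_0$ to $c-ct\in E_0E_1$.
Since $E_1$ centralizes $D_LE_0$, this gives (2) and (3) for $\alpha$.

Next, $\sigma=(-1)\,\omega t$ with $-1\in\gens{s}$, so $\sigma\beta_1\sigma^{-1}=\omega\beta_2\omega^{-1}$.
Conjugation by $\omega$ fixes $t^2D_Rt^{-2}$ and sends $ct^2\in E_2$ to $ct^2-ct\in E_2E_1$.
Since $E_1$ centralizes $(t^2D_Rt^{-2})E_2$, this gives (2) and (3) for $\beta$.
\end{proof}

By Lemma~\ref{lem:K}, the idempotents $e_0,e_1,\kappa_0^L,\kappa_1^R,\varpi$ of $\Q K$ commute with one another.
Let $X$ be the form $\alpha_0+\beta_1$ on the module $(1-e_0)(1-e_1)R$.
Its eigenvalues lie in $\{4,1,-2\}$.
So it is nonsingular and induced from $\Q K$, and its negative part is the image of $\kappa_0^L\kappa_1^R$.
Write $\varpi X$ for its restriction to the image of $\varpi$, and similarly for other forms that commute with $s$.

\begin{prop}\label{prop:cancel}
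In $\cW(\Gamma)$, we have $4[X]=4\ell\,[\varpi X]$.
\end{prop}

We need one elementary operation.
For a map $d:C^0\longra C^1$ of finitely generated projective modules and a hermitian form $h$ on $C^0$, write $[d,h]$ for the form $\left(\begin{smallmatrix}h&d^*\\ d&0\end{smallmatrix}\right)$ on $C^0\oplus(C^1)^*$.

\begin{lem}\label{lem:reduce}
Suppose $d=(d_1,d_2):C^0\longra C_1^1\oplus C_2^1$, where $d_2$ is surjective with kernel $C$.
Then $[d,h]\iso[d_1|C,\,h|C]\oplus\bH(C_2^1)$.
\end{lem}

\begin{proof}
Split $C^0=C\oplus C_2^1$, and put $L:=(C_2^1)^*$.
On $C_2^1\oplus L$ the form is $\left(\begin{smallmatrix}*&1\\ 1&0\end{smallmatrix}\right)$, which is hyperbolic because $2$ is invertible.
The orthogonal complement is isometric to $L^\perp/L=C\oplus(C_1^1)^*$, with the form $[d_1|C,\,h|C]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cancel}]
Let $\tau:=-t\in R$, so that $\tau y_i=y_{i+1}\tau$.
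Consider the forms
\begin{align*}
\Phi&:=[d,h], & d&:=e_1(1-\tau):R\longra e_1R, & h&:=\alpha_0+\beta_1,\\
\Psi&:=[\bar d,\bar h], & \bar d&:=e_1e_2(1-\tau):e_1R\longra e_1e_2R, & \bar h&:=e_1(\alpha_0+\beta_2).
\end{align*}
Under augmentation, $h$ and $\bar h$ become $0$, while $d$ and $\bar d$ become $2$.
So $\Phi$ and $\Psi$ are admissible, as are their orthogonal summands.
We decompose $\Phi$ in two ways.
All the operators in the first two steps below commute with $s$, so those steps remain valid after multiplication by $\varpi$.

First, we claim that
\begin{equation}\label{eqn:first}
[\Phi]=[X]+[\Psi] \qquad\text{and}\qquad [\varpi\Phi]=[\varpi X]+[\varpi\Psi].
\end{equation}
By Lemma~\ref{lem:relations}, the element $h$ commutes with $e_0$ and $e_1$.
Also $d=e_1-\tau e_0$ vanishes on $(1-e_0)(1-e_1)R$.
So $X$ splits off $\Phi$.
What remains has
\[
C^0=e_1R\oplus e_0(1-e_1)R \qquad\text{and}\qquad C^1=e_1e_2R\oplus e_1(1-e_2)R .
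\]
The second component of $d$ is $d_2=e_1(1-e_2)-\tau e_0(1-e_1)$.
It maps $e_0(1-e_1)R$ isomorphically onto $e_1(1-e_2)R$.
Its kernel therefore consists of the elements
\[
\xi ~=~ \eta+\tau^{-1}(1-e_2)\eta \qquad\text{for } \eta\in e_1R .
\]
The second summand of $\xi$ lies in $e_0(1-e_1)R$, and so it is annihilated by $d_1=e_1e_2-\tau e_0e_1$.
Hence $d_1\xi=\bar d\eta$.
The two summands of $\xi$ are $h$-orthogonal, with $\beta_1$ vanishing on the first and $\alpha_0$ on the second.
Hence
\[
\xi^*h\xi' ~=~ \eta^*\alpha_0\eta'+\eta^*(1-e_2)\,\tau\beta_1\tau^{-1}(1-e_2)\eta' ~=~ \eta^*\bar h\eta' .
\]
Now \eqref{eqn:first} follows from Lemma~\ref{lem:reduce}.

Second, left multiplication by $\sigma$ is an isometry from $\Phi$ to $[d',h']$, where
\[
e':=\sigma e_1\sigma^{-1},\qquad d':=e'(1-\tau):R\longra e'R,\qquad h':=\sigma h\sigma^{-1}.
\]
Here we use that $\sigma$ commutes with $t$.
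The idempotent $e'$ is the average over $\F_q(t-t^2)$.
So $e'g=e'(tgt^{-1})$ for each $g\in E_1$.
It follows that $d'g=e'g-e'(tgt^{-1})\tau=gd'$, and that $e_1e'=e_1e_2$.
Also $h'$ commutes with $E_1$, by Lemma~\ref{lem:relations}(2).
Thus the finite group $E_1\rtimes\gens{s}$ acts on $[d',h']$ by isometries.
The summand cut out by $e_1$ is exactly $\Psi$, by Lemma~\ref{lem:relations}(3).
Write $\Theta$ for the summand cut out by $1-e_1$.
Then
\begin{equation}\label{eqn:second}
[\Phi]=[\Theta]+[\Psi] \qquad\text{and}\qquad [\varpi\Phi]=[\varpi\Theta]+[\varpi\Psi].
\end{equation}

Third, the group $E_1\rtimes\gens{s}$ is the affine group of $\F_q$.
It acts on $\Theta$ through the algebra
\[
(1-e_1)\,\Q[E_1\rtimes\gens{s}] ~\iso~ M_\ell(\Q).
\]
The involution on this algebra is the adjoint for a positive definite form on $\Q^\ell$, and $\varpi$ is the orthogonal projection onto a line.
Extend a generator of that line to an orthogonal basis.
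The corresponding matrix units show that $\Theta$ is the orthogonal sum of $\ell$ copies of $\varpi\Theta$, each scaled by a positive rational number.
Every positive rational number is the norm of a rational quaternion, so $4[\Theta]=4\ell\,[\varpi\Theta]$.

By \eqref{eqn:first} and \eqref{eqn:second}, we have $[X]=[\Theta]$ and $[\varpi X]=[\varpi\Theta]$.
The proposition follows.
\end{proof}

\begin{rem}
The following picture explains the proof, but is not used in it.
A character of $V$ is a pattern on the lattice $\gens{t}\times\gens{\sigma}$ that obeys Pascal's rule, so its zeros form triangles.
The form $\Phi$ is a sum over the rows of these triangles, with boundary conditions $\alpha$ and $\beta$ on the left and right sides.
The apexes contribute $X$, and the bases contribute $\Theta$.
Passing from each row to the next identifies the two.
The base has a symmetry $E_1$ that commutes with the boundary conditions, and the apex does not.
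\end{rem}

It remains to identify the resulting classes.
Make $\R[\,\gens{n}: n\mid3\cdot2^a\,]=\cR(\Gamma)$ an algebra by $\gens{n}\gens{n'}:=\gens{\mathrm{lcm}(n,n')}$.
Let $o:\Q D\longra\cR(\Gamma)$ be the linear map that sends an element of order $n$ to $\gens{n}$.
Let $Y\leqslant\cR(\Gamma)$ be the span of the classes $o(z(1-e)\varpi)$, as $z$ ranges over the primitive central idempotents of $\Q D$.

\begin{lem}\label{lem:products}
For all $y,y'\in Y$, the product $\gens{\ell}\,y\,y'$ lies in $\Ker(\iota)\otimes\R$.
\end{lem}

\begin{proof}
By (R), a nonzero multiple of $\ell[\varpi X]-[X]\in L_0^p(\Q K)$ comes from $L_0^s(\Z K)$.
By Proposition~\ref{prop:cancel}, the image of this difference in $\LR_0(\Gamma)=\cR(\Gamma)$ lies in $\Ker(\iota)\otimes\R$.
Since $\ell\varpi-1=\sum_{0<j<\ell}s^j$, this image is the class of
\[
\sum_{0<j<\ell}s^j\,\big((1-e_0)(1-e_1)-2\,\kappa_0^L\kappa_1^R\big) ~\in~ \Q K .
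\]
Every element of the coset $s^jV$ has order $\ell$.
So $s^j(1-e_0)(1-e_1)$ has class zero.
The isomorphism of Lemma~\ref{lem:K} takes $s^j$ to $(s^j,s^j,s^j)$, and $s\bar\kappa^L=\bar\kappa^L$ and $s\bar\kappa^R=\bar\kappa^R$.
Thus it takes $s^j\kappa_0^L\kappa_1^R$ to $s^je_0e_1\otimes\bar\kappa^L\otimes\bar\kappa^R$.
Therefore the class in question is
\[
-2(\ell-1)\,\gens{\ell}\,o(\bar\kappa^L)\,o(\bar\kappa^R).
\]
The choices of $z_L$ and $z_R$ were arbitrary, so the lemma follows by bilinearity.
\end{proof}

\begin{lem}\label{lem:Y}
Let $N$ be the normal closure of $\F_q$ in $D$.
If $\gamma N=\gamma'N$, then $o(\gamma)-o(\gamma')\in Y$.
\end{lem}

\begin{proof}
Suppose $N$ acts nontrivially on the simple algebra $z\,\Q D$.
Then $z(1-e)\neq0$.
Since $(1-e)\varpi$ generates $(1-e)\Q[\F_q\rtimes\gens{s}]\iso M_\ell(\Q)$ as a two-sided ideal, the idempotent $z(1-e)\varpi$ is nonzero.
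Modulo commutators, it is therefore a positive multiple of $z$.
Hence $o(z)\in Y$.

Let $\phi$ be a linear functional on $\cR(\Gamma)$ that vanishes on $Y$.
The function $\phi\circ o$ on $D$ depends only on orders.
So it is a linear combination of the characters of the irreducible rational representations.
Evaluating on each $z$ as above shows that only representations trivial on $N$ occur.
Thus $\phi(o(\gamma))=\phi(o(\gamma'))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}(2)]
First take $q=3$, so that $\ell=2$.
The group $N$ contains elements of order $3$, so $y:=\gens{3}-\gens{1}\in Y$.
For $1\leqslant i\leqslant a$, select a rotation $r\in\mathrm{Dih}$ of order $2^{i-1}$.
Then $(r,1,r^{-1})\in N$, being a commutator of $(r,1,1)$ with a $3$-cycle.
The element $(r,1,r^{-1})\cdot(1\,2)$ has square $(r,r,r^{-2})$, so it has order $2^i$.
It lies in the same coset of $N$ as the transposition $(1\,2)$.
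Hence $y_i:=\gens{2^i}-\gens{2}\in Y$.
By Lemma~\ref{lem:products}, the space $\Ker(\iota)\otimes\R$ contains
\begin{gather*}
\gens{2}\,y^2=\gens{2}-\gens{6},\qquad \gens{2}\,y_i^2=\gens{2^i}^2-2\gens{2^i}+\gens{2}=\gens{2}-\gens{2^i},\\
\gens{2}\,y_i\,y=\gens{3\cdot2^i}-\gens{2^i}-\gens{6}+\gens{2}.
\end{gather*}
So it contains $\gens{n}-\gens{2}$ for every even $n$.

Next take $q=4$, so that $\ell=3$.
Now $N$ contains involutions, so $\gens{2}-\gens{1}\in Y$.
Hence $\Ker(\iota)\otimes\R$ contains $\gens{3}(\gens{2}-\gens{1})^2=\gens{3}-\gens{6}$.
\end{proof}

%------------------------------------------------------------------------------
\section{Application to handlebodies}\label{sec:handles}

In this section, $\Gamma$ is any finitely presented group.
A square matrix over $\Z\Gamma$ is \emph{even} if it equals $T+T^*$ for some $T$.
The map $\mu\longmapsto\mu+\mu^*$ is injective on $\Z\Gamma/\{y-y^*\}$.
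So an even matrix determines a unique quadratic form, and self-intersection numbers below are determined by intersection numbers.
Write $nF$ for the orthogonal sum of $n$ copies of $F$.

The third stage removes the denominators from Section~\ref{sec:forms}.

\begin{lem}\label{lem:integral}
Let $F$ and $F'$ be hermitian matrices over $\Z\Gamma$, possibly singular, that are isometric over $\Q\Gamma$.
There is a simple isometry $8(F\oplus-F')\iso8(F'\oplus-F)$ over $\Z\Gamma$.
\end{lem}

\begin{proof}
Let $g:4F\longra4F'$ be the sum of four copies of a rational isometry.
Select an integer $m>0$ such that $mg$ and $mg^{-1}$ are integral.
By Lagrange's theorem, there is an integral quaternion of norm $m^2-1$.
It gives a $4\times4$ integer matrix $\gamma$ with $\gamma\gamma^T=\gamma^T\gamma=m^2-1$.
This matrix acts on both $4F$ and $4F'$, with adjoint $\gamma^T$, and it commutes with $g$.
Consider
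\[
\Omega ~:=~ \begin{pmatrix}mg&\gamma\\ \gamma^T&mg^{-1}\end{pmatrix} ~:~ 4F\oplus-4F'\longra4F'\oplus-4F .
\]
It is integral, and so is its inverse $\left(\begin{smallmatrix}mg^{-1}&-\gamma\\ -\gamma^T&mg\end{smallmatrix}\right)$.
It is an isometry: on expanding, the cross terms cancel, and the other terms carry the factor $m^2-\gamma\gamma^T=1$.

Put $E:=4F\oplus-4F'$.
Up to a permutation of the basis, $\Omega$ is an isometry $E\longra-E$.
Then $\Omega^{-1}$ is also an isometry $E\longra-E$, and $\Omega\oplus\Omega^{-1}$ has zero Whitehead torsion.
\end{proof}

\begin{prop}\label{prop:absorb}
Let $x\in\Ker(\iota)$.
There exist an admissible even matrix $A$ over $\Z\Gamma$, a simple nonsingular even matrix $Z$ representing $16x$, and a simple isometry
\[
A\oplus Z ~\iso~ A\oplus-Z .
\]
\end{prop}

\begin{proof}
Represent $x$ by a simple nonsingular even matrix $Z_0$.
Over $\Q\Gamma$, there is an isometry $A_0\oplus Z_0\oplus\bH(P)\iso A_0\oplus\bH(P')$ with $A_0$ admissible.
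Any finitely generated projective module carries an admissible form: restrict the unit form from a free module containing it as a summand.
So, by adding to both sides, assume $P$ and the module underlying $A_0$ are free.
Then $P'\oplus P'^*$ is stably free, and $2\bH(P')\iso\bH(P'\oplus P'^*)$.

Double both sides, and add a hyperbolic form on a free module.
We obtain $A_1\oplus Z_1\iso A_1\oplus Z_2$ over $\Q\Gamma$.
Here $A_1=2A_0$, and $Z_1$ and $Z_2$ are simple nonsingular even matrices over $\Z\Gamma$ that represent $2x$ and $0$.
After multiplying its basis by an integer, $A_1$ is an even matrix over $\Z\Gamma$.
Apply Lemma~\ref{lem:integral}, and put $A:=8(A_1\oplus-A_1)$ and $Z:=8(Z_1\oplus-Z_2)$.
\end{proof}

Let $M_0$ be a closed connected oriented smooth $(4k-1)$-manifold with $\pi_1M_0=\Gamma$ and $k>1$.
Let $A$ be an even matrix over $\Z\Gamma$.
Wall's construction \cite[Theorem~5.8]{Wall_book} produces framed immersed $2k$-discs $\Delta_i$ in $M_0\times I$, with intersection matrix $A$, whose boundaries form a framed link in $M_0\times1$.
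This step does not require $A$ to be nonsingular.
Attach $2k$-handles along the link, and call any cobordism so obtained $(W_A;M_0,M_A)$.
The discs and the cores form framed immersed spheres, which give a basis of $H_{2k}(W_A,M_0;\Z\Gamma)$ with intersection matrix $A$.
Note $\pi_1M_A=\Gamma$.
If $A$ is simple and nonsingular, then $M_A\longra M_0$ is a Wall realization of $A$.

The next lemma is standard; we include a proof because $A$ is singular.

\begin{lem}\label{lem:handlebody}
If there is a simple isometry $A\iso A'$, then there is an orientation-preserving diffeomorphism $M_A\longra M_{A'}$ that induces the identity on $\Gamma$.
\end{lem}

\begin{proof}
Give $W_{A'}$ an extra collar $M_0\times[0,2]$.
Place the discs $\Delta_i$ for $A$ in $M_0\times[0,1]$, and place their mirror images in $M_0\times[1,2]$.
The mirror images have intersection matrix $-A$.
Represent the images of the basis vectors under the isometry by framed immersed spheres beyond the collar.
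These have intersection matrix $A$.
Tube each mirror image to the corresponding sphere.
The resulting framed discs have the same framed boundaries as the $\Delta_i$, and all of their intersection and self-intersection numbers vanish.

Since $4k\geqslant8$, the Whitney trick makes them disjointly embedded in the complement of $M_0\times[0,1)$.
Together with $M_0\times[0,1]$, their tubular neighborhoods form a copy of $W_A$ inside $W_{A'}$.
The inclusion induces the given isometry on $H_{2k}(-,M_0;\Z\Gamma)$, so it is a simple homotopy equivalence.
The discs have codimension at least $4$, so the complement of $W_A$ has fundamental group $\Gamma$.
By excision, this complement is an $s$-cobordism from $M_A$ to $M_{A'}$.
Apply the $s$-cobordism theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
Let $M_0$ be the boundary of a smooth regular neighborhood in $\R^{4k}$ of a presentation $2$-complex for $\Gamma$.
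Then $\pi_1M_0=\Gamma$, and $H_i(M_0)=0$ for $2<i<4k-3$.
For each $x_j$, take $A_j$ and $Z_j$ from Proposition~\ref{prop:absorb}.
Define $A:=A_1\oplus\cdots\oplus A_r$ and $M:=M_A$.

Consider the map $H_{2k}(W_A;\Q)\longra H_{2k}(W_A,M;\Q)$.
On the span of the handle spheres, it is the augmentation of $A$, which is invertible because $A$ is admissible.
The exact sequences of the pairs $(W_A,M_0)$ and $(W_A,M)$ then give $H_*(M;\Q)\iso H_*(M_0;\Q)$.

Wall's construction for $\pm Z_j$ on $M$ takes place in a neighborhood of a $1$-complex.
By general position, it misses the handles of $W_A$.
So the Wall realization of $\pm Z_j$ on $M$ is a manifold $M_{A\oplus\pm Z_j}$.
There is a simple isometry $A\oplus Z_j\iso A\oplus-Z_j$, and Lemma~\ref{lem:handlebody} finishes the proof.
\end{proof}

%------------------------------------------------------------------------------
\section{The affine action of the self-equivalences}\label{sec:action}

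Let $\Gamma$ be the group of Theorem~\ref{thm:algebra}.
Select $x_1,\ldots,x_r\in\Ker(\iota)$ whose real span contains all $\gens{n}-\gens{n'}$ with $n,n'>1$.
Let $M$ be the manifold that Theorem~\ref{thm:geometry} provides for them.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The integer $3\cdot2^a$ has $2a+2$ divisors, so $\Nfin(\Gamma)=2a+1$.
We use the surgery exact sequence of abelian groups \cite[Theorem~18.5]{Ranicki_top}:
\[
H_{4k}(M;\bL\gens{1})\longra L_{4k}(\Z\Gamma)\xrightarrow{~\partial~}\cS(M)\longra H_{4k-1}(M;\bL\gens{1}).
\]
The choice of decoration $s$ or $h$ changes $L_{4k}(\Z\Gamma)$ only by $2$-torsion.
Rationally, $H_m(M;\bL\gens{1})$ is the sum of the $H_{m-4j}(M;\Q)$ for $j>0$.
So the last term is finite, and the first is rationally $H_0(M;\Q)$, which maps onto the span of $\gens{1}$.
Therefore $\cS(M)\otimes\R$ has basis $\{\partial\gens{n}:n>1\}$.
This proves (1).

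Let $f_\pm:M_\pm\longra M$ be the Wall realizations of $\pm16x_j$, and let $\phi:M_-\longra M_+$ be the diffeomorphism.
Write $\bar f_-$ for a homotopy inverse of $f_-$, and define
\[
u_j ~:=~ f_+\circ\phi\circ\bar f_- ~\in~ \hMod^+(M).
\]
This is a simple equivalence, and $u_j\cdot[f_-]=[f_+]$.
It induces the identity on $\Gamma$, so $(u_j)_*$ fixes $\Img\,\partial$ pointwise.
Then \eqref{eqn:comp} reads $[u_j]-\partial(16x_j)=\partial(16x_j)$.
Hence $[u_j]=\partial(32x_j)$.
By \eqref{eqn:comp} and \eqref{eqn:power}, for all integers $n_j$ we obtain
\[
[u_1^{n_1}\circ\cdots\circ u_r^{n_r}] ~=~ \partial\big(32(n_1x_1+\cdots+n_rx_r)\big).
\]
These elements form a subgroup of rank at least $2a$.
Each has the form $u\cdot0-0$, so it vanishes in $\widetilde{\cS}(M)$.
Thus $\widetilde{\cS}(M)$ has rank at most one.

To finish both (2) and (3), it suffices to show that the rank is at least one.
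Define $\lambda:\cS(M)\longra\R$ by $\lambda(\partial\gens{n}):=1$ for $n>1$.
By Theorem~\ref{thm:algebra}(1), we have $\lambda\circ\partial=\sign-\sign^{(2)}$.
Up to sign, this is the change under Wall realization of the Chang--Weinberger invariant, which is an oriented topological $h$-cobordism invariant \cite{CW}.
So $\lambda(\partial x)=0$ whenever $\partial x$ is represented by an element of $\hMod^+(M)$.

Let $u\in\hMod^+(M)$ be arbitrary.
Its linear part $u_*$ is the identity on $\cS(M)\otimes\R$, since automorphisms of $\Gamma$ fix each $\gens{n}$.
Also $u$ permutes the finite set $\cS(M)/\Img\,\partial$, so $[u^n]=u^n\cdot0\in\Img\,\partial$ for some $n>0$.
Using \eqref{eqn:power} in $\cS(M)\otimes\R$, we find $n\lambda[u]=\lambda[u^n]=0$.
Hence $\lambda(u\cdot\theta-\theta)=0$ for all $\theta$.
Therefore $\lambda$ descends to a nonzero homomorphism $\widetilde{\cS}(M)\longra\R$.
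\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rho}]
Since $\eta(M_+)=\eta(M_-)$, we have $\lambda(x_j)=0$ for each $j$.
So the linear extension of $\lambda$ takes the same value on all $\gens{n}$ with $n>1$.
By Theorem~\ref{thm:algebra}(1), such functionals are spanned by $\sign$ and $\sign^{(2)}$.
\end{proof}

\begin{rem}
Theorem~\ref{thm:rank} is consistent with the earlier positive results.
The linear parts $u_*$ act trivially on $\cS(M)\otimes\R$, so the quotient studied in \cite{WXY} has the full rank $2a+1$.
The group $\Gamma$ is not residually finite, as \cite{WY} requires of a counterexample.
Indeed, in any finite quotient of $G_q$, the subgroup $E_0$ has the same image as $E_i$ for some $i>0$, and so it centralizes the image of $D_L$.
Our groups contain infinite locally finite subgroups.
We do not know whether the conjecture holds for groups with a bound on the orders of their finite subgroups.
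\end{rem}

%------------------------------------------------------------------------------
\end{document}
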